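\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TL}{\mathbb T_L}
\newcommand{\EE}{\mathbb E}
\newcommand{\Gr}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\HS}{\mathrm{HS}}
\title[Screening in disordered solids]{Screening in the reduced
Hartree--Fock model of disordered solids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We solve the reduced Hartree--Fock equations with Coulomb interaction for
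infinite systems of nuclei that need not be periodic. The basic estimate is
$a\rho^{2/3}-C\le\varphi\le C(1+V)$, where $\varphi$ is the self-consistent
potential and $V$ is a truncated potential of the nearby nuclei. At zero
temperature the constants depend neither on the nuclear charges nor on their
positions. This estimate and the existence theorem also allow a local
exchange term. For stationary ergodic nuclei with a finite third moment, we
construct a stationary potential, derive the self-consistent equation for
every minimizer of the energy per unit volume, and prove convergence of the
supercell model. This settles the Coulomb case left open by Canc\`es,
Lahbabi, and Lewin. At every positive temperature, for nuclei with bounded
local charge and no large voids, the solution is unique and defects of any
size are screened exponentially. The proof adapts a convex comparison between
density and potential, with a high-density cutoff, that Benguria and
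Siedentop used to bound the excess charge. Above the cutoff the Pauli
principle takes the place of the maximum principle.
\end{abstract}
\maketitle

\section{Introduction}

The self-consistent potential $\varphi$ of a solid is the Coulomb potential
of $m-\rho$, where $m$ is the nuclear charge distribution and $\rho$ is the
electronic density. In an infinite solid the integral defining $\varphi$ need
not converge. Neutrality on average is not enough: independent fluctuations
of the charges of the unit cells in a box of side $L$ create a potential of
order $L^{1/2}$. The existence of a mean-field Hamiltonian for an alloy or a
glass is therefore already a statement about screening.

For orbital-free functionals this question is well understood. Catto,
Le~Bris, and Lions \cite{CLBL98} solved the Thomas--Fermi--Weizs\"acker
equations for general infinite distributions of nuclei. Blanc, Le~Bris, and
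Lions \cite{BLL} treated random nuclei, and Nazar and Ortner \cite{NO} proved
that the solution depends on distant nuclei only through exponentially small
terms. These results rest on pointwise bounds for $\rho$ and $\varphi$ that
are uniform in the size of the system. Bounds of this type go back to the
work of Benguria and Lieb \cite{BL} and Solovej \cite{So90} on negative ions.

Much less is known once the electrons are described by a density matrix. The
simplest such model is reduced Hartree--Fock theory \cite{So91}. Its
thermodynamic limit was established for perfect crystals in \cite{CLBL01} and
for local defects in insulators in \cite{CDL}. Canc\`es, Lahbabi, and Lewin
\cite{CLL} introduced the model for stationary random nuclei. They proved
existence of a minimizer and uniqueness of its density, for Yukawa and for
Coulomb interactions. They obtained the self-consistent equation and the
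convergence of the supercell model only in the Yukawa case. For Coulomb
forces, finite energy controls the electric field but gives no potential.
Lahbabi's theory of extended defects \cite{La} also uses a short-range
interaction. For the many-body Hamiltonian with random nuclei, Blanc and
Lewin \cite{BlLe} proved that the energy per unit volume has a limit.

At positive temperature there are perturbative results with the Coulomb
interaction. Levitt \cite{Le} showed that small defects in a periodic crystal
are totally screened. Chenn and Zhang \cite{CZ} constructed the stationary
solution for a small background charge of Anderson type. We know of no
earlier existence, uniqueness, or locality theorem for general nonperiodic
nuclei, at zero or at positive temperature.

Our starting point is the recent excess-charge estimate of Benguria and
Siedentop \cite{BS} for the Engel--Dreizler functional. They combine a
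Sommerfeld upper bound with a lower bound for the potential by a convex
function of the density variable. Their observation is that the scalar
inequality behind the lower bound is needed only below a density cutoff. Its
failure above the cutoff is put into a Newton potential and controlled by a
separate coercivity estimate. This division suits density-matrix models.
There the differential inequality for $\sqrt\rho$ contains no Thomas--Fermi
term, so the scalar inequality fails at all high densities. Other recent
estimates uniform in the nuclear charges concern the excess charge of finite
molecules \cite{OpenAI,Wu}; we do not use them.

Theorem~\ref{thm:main} gives two-sided bounds for $\varphi$ and the existence
of infinite-volume solutions. Theorem~\ref{thm:screen} gives uniqueness and
exponential screening at positive temperature with no smallness assumption.
It is a form of Kohn's nearsightedness principle \cite{Kohn} that includes
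the self-consistent Coulomb field. Theorem~\ref{thm:random} settles the
Coulomb case of \cite{CLL} under a third-moment condition on the local
nuclear charge.

The lower bound is the central point, and its proof has two parts. Let $M$ be
the least constant for which $a\rho^{2/3}\le\varphi+M$. Poisson's equation
makes $\varphi+M$ superharmonic after the addition of a Green potential,
which we estimate on the scale of the local Fermi wavelength. A pointwise
form of the Pauli principle then shows that equality cannot occur above a
fixed density. Below that density the convex comparison applies and bounds
$M$. At positive temperature the absence of large voids replaces this last
step.

Section~\ref{sec:model} contains the statements and
Section~\ref{sec:frame} the prerequisites. The Sommerfeld estimate, the Pauli
bound, and the comparison occupy Sections~\ref{sec:som}--\ref{sec:comp}. The
infinite-volume limit is taken in Section~\ref{sec:limit}.
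Sections~\ref{sec:screen} and~\ref{sec:random} treat positive temperature and
random nuclei. Two technical proofs are given in the appendices.

\section{The model and the main results}\label{sec:model}

We use units in which the kinetic energy is $-\Delta$ and the Coulomb kernel
is $|x|^{-1}$. Spin would only change the constants and is omitted. The
nuclei are described by a nonzero, nonnegative, locally finite measure $m$ on
$\R^3$; point charges are allowed. Put
\[
 V=m*\bigl(|\cdot|^{-1}-\tfrac13\bigr)_+,\qquad
 -\Delta V=4\pi(m-\widetilde m).
\]
Thus $\widetilde m$ is obtained by spreading each charge over a sphere of
radius $3$. The definition and Minkowski's inequality give
\begin{equation}\label{eq:V}
 m(B(x,2))\le6V(x),\qquad
 \|V\|_{L^q(B(x,2))}\le C_q\,m(B(x,5))\quad(1\le q<3).
\end{equation}

A density matrix is a locally trace class operator $0\le\gamma\le1$. For an
orthonormal basis $(e_j)$, its density and kinetic energy density are
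$\rho=\sum_j|\gamma^{1/2}e_j|^2$ and $\tau=\sum_j|\nabla\gamma^{1/2}e_j|^2$.
Fix a temperature $T\ge0$ and a continuous function $v$ with
\[
 0\le v(s)\le b\,s^{1/3}\qquad(s\ge0).
\]
Reduced Hartree--Fock theory is the case $v=0$. The choice $v(s)=bs^{1/3}$
gives the Kohn--Sham model with Dirac exchange. The equations are
\begin{equation}\label{eq:poisson}
 -\Delta\varphi=4\pi(m-\rho),\qquad h=-\Delta-W,\qquad W=\varphi+v(\rho),
\end{equation}
and, with $f(s)=(1+e^{s/T})^{-1}$,
\begin{equation}\label{eq:fermi}
 \gamma=f(h)\quad\text{if }T>0,\qquad
 \one(h<0)\le\gamma\le\one(h\le0)\quad\text{if }T=0.
\end{equation}
The Fermi level is included in $\varphi$.

A \emph{solution on $\R^3$} is a pair $(\gamma,\varphi)$, with real
$\varphi\in L^2_{\rm loc}$, such that $h$ is essentially self-adjoint on
$C_c^\infty$ and \eqref{eq:poisson}--\eqref{eq:fermi} hold. If $m$ is
$L\Z^3$-periodic, a \emph{solution on the torus} $\TL=\R^3/L\Z^3$ is defined
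in the same way with operators on $L^2(\TL)$. We always take $L\ge10$ and
regard functions on $\TL$ as periodic functions. For general $m$, a
\emph{supercell solution} is a solution on $\TL$ for the periodic extension
$m_L$ of the restriction of $m$ to $\Lambda_L=[-L/2,L/2)^3$.

We shall refer to three conditions, each required for all $x\in\R^3$:
\begin{align}
 m(B(x,1))&\le C_m(1+|x|),\label{eq:growth}\\
 m(B(x,R_0))&\ge z_0>0,\label{eq:lower}\\
 m(B(x,1))&\le z_1.\label{eq:upper}
\end{align}

\begin{theorem}[Universal bounds and existence]\label{thm:main}
Let $T\ge0$. If $T>0$, assume \eqref{eq:lower}. There are an absolute
constant $a>0$ and a constant $C_*$ with the following properties.
\begin{enumerate}
\item[(i)] If $m$ is $L\Z^3$-periodic, every solution on $\TL$ satisfies
\begin{equation}\label{eq:main}
 \boxed{\;a\rho^{2/3}-C_*\le\varphi\le C_*(1+V).\;}
\end{equation}
\item[(ii)] If $m$ satisfies \eqref{eq:growth}, there is a solution on $\R^3$
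satisfying \eqref{eq:main}.
\end{enumerate}
For $T=0$ the constant $C_*$ depends only on $b$. For $T>0$ it depends only
on $b,T,R_0,z_0$.
\end{theorem}

At $T=0$ this covers glasses, quasicrystals, dislocations, surfaces, and
voids of any size. No spectral gap is assumed. In the next theorem
$L^2_{\rm unif}$ is the space with norm $\sup_x\|\cdot\|_{L^2(B(x,1))}$.

\begin{theorem}[Exponential screening]\label{thm:screen}
Let $T>0$ and $v=0$. If $m$ satisfies \eqref{eq:lower} and \eqref{eq:upper},
there is exactly one solution on $\R^3$ with $\varphi\in L^2_{\rm unif}$. The
solutions for two such measures $m_1,m_2$ satisfy, on every ball $B=B(x,1)$,
\begin{equation}\label{eq:screen}
 \|\varphi_1-\varphi_2\|_{L^2(B)}+\|\rho_1-\rho_2\|_{L^2(B)}
 +\|\one_B(\gamma_1-\gamma_2)\|_{\HS}
 \le C\int e^{-\delta|x-y|}\dd|m_1-m_2|(y),
\end{equation}
where $C,\delta>0$ depend only on $T,R_0,z_0,z_1$.
\end{theorem}

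\begin{corollary}[Neutrality of defects]
If, in addition, $|m_1-m_2|$ has finite mass, then $\rho_1-\rho_2\in L^1$ and
$\int(\rho_1-\rho_2)=(m_1-m_2)(\R^3)$.
\end{corollary}
\begin{proof}
Integrating \eqref{eq:screen} in $x$ shows that $\varphi_1-\varphi_2$ and
$\rho_1-\rho_2$ are integrable. Test the difference of the Poisson equations
with $\chi(\cdot/R)$, where $\chi\in C_c^\infty$ and $\chi(0)=1$, and let
$R\to\infty$.
\end{proof}

Now let $T=0$ and $v=0$. Consider a probability space with an ergodic
measure-preserving action of $\Z^3$. A random measure, function, or operator
is \emph{stationary} if this action translates it in space. Let $m$ be
stationary and put $Q=[0,1)^3$. An \emph{admissible pair} consists of a
stationary density matrix $\gamma$ and a stationary vector field $F$ with
\[
 \dv F=4\pi(\widetilde m-\rho),\qquad
 \EE\int_Q(\rho+\tau+|F|^2)<\infty.
\]
Such a pair is neutral on average. Its energy per unit volume is
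\begin{equation}\label{eq:energy}
 \mathcal E[\gamma,F]=\EE\int_Q\mathfrak e,\qquad
 \mathfrak e=\tau-V\rho+\frac{|F|^2}{8\pi}.
\end{equation}
Minimizing over $F$ gives the Coulomb energy per unit volume of
$\widetilde m-\rho$. For smeared nuclei the result is the functional of
\cite{CLL}, up to a constant depending only on the law of $m$. The form
\eqref{eq:energy} remains finite for point nuclei. Let $I=\inf\mathcal E$.
Let $E_L$ be the minimum of $\int_{\TL}\mathfrak e$ for the nuclei $m_L$,
over density matrices and fields on $\TL$ subject to the same divergence
constraint.

\begin{theorem}[Random nuclei]\label{thm:random}
Let $T=0$, $v=0$, and $0<\EE\,m(Q)^3<\infty$.
\begin{enumerate}
\item[(i)] There is a stationary pair $(\gamma,\varphi)$ that is almost
surely a solution on $\R^3$ satisfying \eqref{eq:main}.
\item[(ii)] An admissible pair $(\gamma',F')$ minimizes $\mathcal E$ if and
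only if, almost surely, $F'=-\nabla(\varphi-V)$ and
\begin{equation}\label{eq:scf}
 \boxed{\;\one(-\Delta-\varphi<0)\le\gamma'\le\one(-\Delta-\varphi\le0).\;}
\end{equation}
\item[(iii)] As $L\to\infty$ through even integers, $L^{-3}E_L\to I$ almost
surely, and $L^{-3}\EE E_L=I+O(L^{-1})$. Almost surely, any supercell
potentials $\varphi_L$ satisfy
\[
 L^{-3}\int_{B(0,L/5)}|\nabla(\varphi_L-\varphi)|^2=O(L^{-2}).
\]
\end{enumerate}
\end{theorem}

No mixing condition is imposed. Random alloys with bounded charges, lattices
with independent Gaussian displacements, and Poisson nuclei are all included.
We do not prove uniqueness when $v\ne0$. Nor do we prove it at $T=0$ for an
individual configuration, where we obtain only the mean-square estimate of
Corollary~\ref{cor:local}. The constants are not computed.

\section{Variational framework and localization}\label{sec:frame}

For real $\chi\in C_c^\infty$ put
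\begin{equation}\label{eq:K}
 K_\chi[\gamma]=\Tr(-\Delta\,\chi\gamma\chi)
 =\int(\chi^2\tau-\chi\Delta\chi\,\rho).
\end{equation}
We use three standard facts.

\smallskip\noindent\textit{The Lieb--Thirring inequality} \cite{LT}. If
$0\le\chi\le1$, then $K_\chi[\gamma]\ge c\int(\chi^2\rho)^{5/3}$.

\smallskip\noindent\textit{Kato's inequality} \cite[Chapter~6]{Ponce}. If
$w,g\in L^1_{\rm loc}$ and $\Delta w\ge g$ in distributions, then
$\Delta w_+\ge\one_{\{w>0\}}g$.

\smallskip\noindent\textit{Local boundedness} \cite[Theorem~4.1]{HL}. If
$0\le u\in H^1$ and $-\Delta u\le Yu$ in $B=B(0,1/2)$, with
$\|Y\|_{L^2(B)}\le D$, then $\sup_{B(0,1/4)}u\le C_D\|u\|_{L^2(B)}$.

\subsection{Solutions on the torus}

\begin{lemma}\label{lem:torus}
For periodic $m$ there is a solution on $\TL$. If $T=0$ and $v=0$, it can be
chosen to attain $E_L$. For every solution, $\rho$ and $\phi:=\varphi-V$ are
continuous. If $T=0$, then $u=\sqrt\rho$ belongs to $H^1$ and
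\begin{equation}\label{eq:HO}
 -\Delta u\le Wu.
\end{equation}
\end{lemma}
\begin{proof}
Minimize
\[
 \int_{\TL}\Bigl(\tau-V\rho+\frac{|\nabla\phi|^2}{8\pi}-\int_0^\rho v\Bigr)
 +T\Tr\bigl(\gamma\log\gamma+(1-\gamma)\log(1-\gamma)\bigr)
\]
subject to $\Tr\gamma=m(\TL)$, where $-\Delta\phi=4\pi(\widetilde m-\rho)$.
Each negative term is bounded by an arbitrarily small multiple of the kinetic
energy plus a constant. Sets of bounded kinetic energy are compact in trace
norm. On them the kinetic energy is lower semicontinuous and the other terms
are continuous. Hence a minimizer exists.

Vary it along segments. Since the last term is convex, the minimizer also
minimizes the functional in which the integral is replaced by its
linearization. The minimizers of that functional at fixed trace have the form
\eqref{eq:fermi}, once the chemical potential is added to $\phi$.

For any solution $W\in L^2$, so $h$ has domain $H^2$. Its normalized
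eigenfunctions and eigenvalues satisfy $\|u_j\|_\infty\le C(1+|\epsilon_j|)$
and $\epsilon_j\ge cj^{2/3}-C$, with constants depending on the solution.
Thus $\rho$ is continuous, and Poisson's equation shows that $\phi$ is
continuous too.

At $T=0$ one has $u=|\mathbf u|$ for a finite vector $\mathbf u$ of
eigenfunctions with nonpositive eigenvalues. The inequality
$\Delta|\mathbf u|\ge\operatorname{Re}(\overline{\mathbf u}\cdot
\Delta\mathbf u)/|\mathbf u|$ gives \eqref{eq:HO}, as in \cite{HO}.
\end{proof}

On the torus we always use the representative $\varphi=V+\phi$. It is locally
the sum of a superharmonic and a continuous function. In particular it is
lower semicontinuous, and at every point it is the limit of its averages over
small balls.

\subsection{The localization identity}

The following lemma is proved in Appendix~\ref{app:sa}.

\begin{lemma}\label{lem:sa}
If $m$ satisfies \eqref{eq:growth} and $|W|\le C(1+V)$, then $-\Delta-W$ is
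essentially self-adjoint on $C_c^\infty(\R^3)$. The domain of its closure is
contained in $H^2_{\rm loc}$.
\end{lemma}

The bounds \eqref{eq:main} imply $|W|\le C(1+V)$ and
$\rho\le C(1+V)^{3/2}$, so that $\rho\in L^{5/3}_{\rm loc}$. We write
$h_\pm=\max\{\pm h,0\}$.

\begin{lemma}\label{lem:ims}
Let $h=-\Delta-W$, either on a torus with $W\in L^2$ or on $\R^3$ as in
Lemma~\ref{lem:sa}. Let $\one(h<0)\le\gamma\le\one(h\le0)$ have density
$\rho\in L^{5/3}_{\rm loc}$. Then
\begin{equation}\label{eq:ims}
 K_\chi[\gamma]+\Tr(\chi h_-\chi)=\int(W\chi^2+|\nabla\chi|^2)\rho.
\end{equation}
\end{lemma}
\begin{proof}
For $u$ in the domain of $h$, integration by parts gives
\[
 \|\nabla(\chi u)\|_2^2-\operatorname{Re}\langle\chi u,\chi hu\rangle
 =\int(W\chi^2+|\nabla\chi|^2)|u|^2.
\]
The operator $\gamma$ commutes with $h$, and $h\gamma=-h_-$. Take
$u=\gamma^{1/2}\one(h\ge-n)e_j$ and sum over $j$. Then let $n\to\infty$,
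using monotone convergence on the left and dominated convergence on the
right.
\end{proof}

\section{A universal Sommerfeld estimate}\label{sec:som}

The upper bound uses only that the states of negative energy are at least
half filled. As in \cite{BL,So90,BS}, we test $h$ in a small ball and compare
the result with Poisson's equation.

\begin{proposition}\label{prop:som}
Every solution on $\TL$ satisfies $\varphi\le C(1+V)$, where $C$ depends only
on $b$.
\end{proposition}
\begin{proof}
It suffices to consider the origin. Put $n=m(B(0,2))$ and
$U=(\one_{B(0,2)}m)*|\cdot|^{-1}$. In $B(0,2)$ we have $\varphi=U+w$, where
$w$ is continuous and $\Delta w=4\pi\rho$. Since $U(0)\le V(0)+n/3$ and
$n\le6V(0)$, it is enough to prove $w(0)\le C(1+n)$. We may assume $w(0)>0$.

Let $y_0$ maximize $(1-|y|)^4w(y)$ on the closed unit ball. Put $t=w(y_0)$
and $s=(1-|y_0|)/2$. Then $w(0)\le16s^4t$, and $w\le16t$ on $B(y_0,s)$. By
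Newton's theorem the mean of $w$ over $\partial B(y_0,s)$ equals
\[
 t+\int_{B(y_0,s)}\bigl(|y-y_0|^{-1}-s^{-1}\bigr)\rho(y)\dd y.
\]
With $B'=B(y_0,s/2)$ it follows that
\begin{equation}\label{eq:riesz}
 \int_{B'}\rho\le15ts.
\end{equation}

Choose $\chi\in C_c^\infty(B')$ radial about $y_0$, with $0\le\chi\le1$,
$\int\chi^2\ge cs^3$, and $|\nabla\chi|\le C/s$. Since $W\ge w$ and $w$ is
subharmonic, $\int W\chi^2\ge t\int\chi^2$. Put $\chi_k(y)=\chi(y)e^{ik\cdot
y}$. The inequalities $h_-\ge0$ and $h_-\ge-h$ give
\begin{equation}\label{eq:somlow}
 \Tr(\chi h_-\chi)=\int_{\R^3}\langle\chi_k,h_-\chi_k\rangle
 \frac{\dd k}{(2\pi)^3}
 \ge cs^3\int_{\R^3}(t-Cs^{-2}-k^2)_+\dd k
 =c's^3(t-Cs^{-2})_+^{5/2}.
\end{equation}

For an upper bound apply \eqref{eq:ims} to $P=\one(h<0)$. At every
temperature $P\le2\gamma$, so its density satisfies $\rho_P\le2\rho$. The
Lieb--Thirring and Young inequalities yield
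\[
 \int(U+v(\rho))\chi^2\rho_P-K_\chi[P]
 \le C\int_{B'}(U+v(\rho))^{5/2}\le C(n^{5/2}+1+ts).
\]
Here we used $v(\rho)^{5/2}\le b^{5/2}(1+\rho)$ and \eqref{eq:riesz}. The
remaining terms of \eqref{eq:ims} satisfy
$\int(w\chi^2+|\nabla\chi|^2)\rho_P\le C(t+s^{-2})ts$.

Combine these bounds with \eqref{eq:somlow} and multiply by $s^7$. For
$X=s^4t$ we obtain
\[
 (X-C)_+^{5/2}\le C(X^2+X+1+n^{5/2}).
\]
Hence $X\le C(1+n)$.
\end{proof}

\section{Coercivity from the Pauli principle}\label{sec:pauli}

The next estimate replaces the Thomas--Fermi term of orbital-free models. It
needs no information about the potential outside one ball.

\begin{lemma}\label{lem:pauli}
Let $W\in L^2(\TL)$, and let $\sigma$ be the density of
$\one(-\Delta-W\le0)$. Suppose that $0<r\le1$, $M\ge0$, $Y\ge0$, and
\[
 W\le Y-M\quad\text{on }B(x,r),\qquad \|Y\|_{L^2(B(x,r))}\le Dr^{-1/2}.
\]
Then $\sigma(x)\le C_D\,r^{-3}(1+Mr^2)^{-1}$.
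\end{lemma}
\begin{proof}
By scaling we may take $r=1$ and $x=0$. Constants in this proof depend on
$D$. Sobolev's inequality gives $Y\one_{B(0,1)}\le-\frac12\Delta+C$. For
$0\le\chi\le1$ supported in the unit ball, \eqref{eq:ims} and the
Lieb--Thirring inequality therefore imply
\[
 c\int(\chi^2\sigma)^{5/3}+M\int\chi^2\sigma
 \le\int(C\chi^2+|\nabla\chi|^2)\sigma.
\]
Put $N(s)=\int_{B(0,s)}\sigma$. Take $\chi=1$ on $B(0,s)$, with support in
$B(0,(1+s)/2)$. H\"older's inequality gives
\begin{equation}\label{eq:iterate}
 N(s)^{5/3}+MN(s)\le C(1-s)^{-2}N\bigl(\tfrac{1+s}2\bigr)\qquad(0<s<1).
\end{equation}
The number $S=\sup_s(1-s)^3N(s)$ is finite. Multiplying \eqref{eq:iterate} by
$(1-s)^5$ gives $S^{5/3}\le CS$, so $S\le C$. A second use of
\eqref{eq:iterate} gives $N(1/2)\le C/(1+M)$.

As in \eqref{eq:HO}, $-\Delta\sqrt\sigma\le Y\sqrt\sigma$ in the unit ball.
Local boundedness now yields $\sigma(0)\le CN(1/2)$.
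\end{proof}

\section{A convex comparison with a density cutoff}\label{sec:comp}

\subsection{Correction by a Green potential}

To apply Lemma~\ref{lem:pauli} we must pass from the value of the potential
at one point to its norm on a ball, which may contain nuclei of arbitrary
charge. Let $\Gr$ denote the Dirichlet Green operator of $-\Delta$ in a ball.
It maps $L^{5/3}$ to continuous functions that vanish on the boundary. In
Appendix~\ref{app:green} we show that every nonnegative superharmonic
function $H$ in the unit ball satisfies
\begin{equation}\label{eq:green}
 \Gr(H^{3/2})(0)\le C_1H(0)^{3/2}.
\end{equation}

\begin{lemma}\label{lem:harnack}
There are absolute constants $c_0,D_0>0$ with the following property. Let
$\psi\ge0$ be locally the sum of a superharmonic and a continuous function on
$\R^3$, and let $\Delta\psi\le\kappa\psi^{3/2}$ with $\kappa>0$. If
$\psi(x)\le r^{-2}$ and $\kappa r\le c_0$, then
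$\|\psi\|_{L^2(B(x,r))}\le D_0r^{-1/2}$.
\end{lemma}
\begin{proof}
Replace $\psi$ by $r^2\psi(x+2r\,\cdot)$. Then $\psi(0)\le1$ and
$\Delta\psi\le k\psi^{3/2}$ with $k=4\kappa r$. Also $\psi\in L^{5/2}_{\rm
loc}$. In the unit ball set
\[
 \Psi=k\Gr(\psi^{3/2}),\qquad H=\psi+\Psi.
\]
The function $H$ is nonnegative and superharmonic, and $H(0)<\infty$.

For $0<\theta<1$ put $z=\Psi-k\Gr((\theta H)^{3/2})$. Then
\[
 \Delta\bigl(z-(1-\theta)H\bigr)\ge k\bigl((\theta H)^{3/2}-\psi^{3/2}\bigr).
\]
Where $z>(1-\theta)H$, we have $\Psi>(1-\theta)H$ and hence $\psi<\theta H$.
By Kato's inequality, $(z-(1-\theta)H)_+$ is subharmonic. It is at most
$|z|$, which vanishes on the boundary, so it is zero. Evaluating at the
origin and using \eqref{eq:green}, we find
\[
 \theta H(0)-kC_1(\theta H(0))^{3/2}\le H(0)-\Psi(0)\le1.
\]
If $H(0)>2$, we can choose $\theta H(0)=2$. For small $c_0$ this is a
contradiction. Hence $H(0)\le2$. The weak Harnack inequality for superharmonic
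functions gives $\|H\|_{L^2(B(0,1/2))}\le C$. Since $\psi\le H$, scaling back
proves the lemma.
\end{proof}

\subsection{The density cutoff}

Fix a solution on $\TL$. For a constant $A$ to be chosen below, put
\[
 u=\sqrt\rho,\qquad G(u)=A^{-2/3}u^{4/3},\qquad
 w=G(u)-\varphi,\qquad M=\max_{\TL}w.
\]
The maximum exists because $w$ is upper semicontinuous. We have to bound $M$
from above, so we assume $M>0$. The function $\psi=\varphi+M\ge G(u)$
satisfies
\begin{equation}\label{eq:psi}
 \rho\le A\psi^{3/2},\qquad
 \Delta\psi\le4\pi A\psi^{3/2}-4\pi m,\qquad
 W\le2\psi+b^2A^{2/3}-M.
\end{equation}
The last inequality follows from $v(\rho)\le bA^{1/3}\psi^{1/2}$. Set
\[
 p=1+T+b^2A^{2/3}+(4\pi A/c_0)^2.
\]

\begin{lemma}\label{lem:cutoff}
There is an absolute constant $C_2$, independent of $A$, such that
\begin{equation}\label{eq:cutoff}
 \rho\le C_2(\psi+p)^{3/2}\min\Bigl\{1,\frac{\psi+p}M\Bigr\}.
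\end{equation}
\end{lemma}
\begin{proof}
Let $\psi(x)<\infty$ and $E\in\R$. Define $r\le1$ by $r^{-2}=\psi(x)+p+E_+$.
Lemma~\ref{lem:harnack} applies with $\kappa=4\pi A$. Hence
$Y=2\psi+r^{-2}$ satisfies
\[
 W+E\le Y-M,\qquad \|Y\|_{L^2(B(x,r))}\le(2D_0+3)r^{-1/2}.
\]
By Lemma~\ref{lem:pauli}, the density $\sigma_E$ of $\one(h\le E)$ obeys
$\sigma_E(x)\le C\min\{r^{-3},r^{-5}/M\}$ with an absolute constant.

If $T=0$, use $\rho\le\sigma_0$. If $T>0$, use
$\rho=\int\sigma_E|f'(E)|\dd E$ and $r^{-2}\le(\psi(x)+p)(1+E_+/T)$. The
integral $\int(1+E_+/T)^{5/2}|f'(E)|\dd E$ is finite and independent of $T$.
\end{proof}

We now fix $A=8C_2$ and $a=A^{-2/3}$. Then \eqref{eq:cutoff} gives
$G(u)\le(\psi+p)/4$. Where $w>M-p/4$, we also have $\psi<G(u)+p/4$. Therefore
\begin{equation}\label{eq:contact}
 G(u)\le\psi\le p\qquad\text{on }\{w>M-p/4\}.
\end{equation}
Thus $w$ can approach its maximum only below a fixed density.

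\subsection{The comparison below the cutoff}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(i)]
The upper bound is Proposition~\ref{prop:som}. It remains to bound $M$.

\smallskip\noindent\textit{Zero temperature.}\quad
The function $G$ is increasing, convex, and $C^1$, with $uG'(u)=\frac43G(u)$.
Mollify \eqref{eq:HO}, apply the chain rule, and pass to the limit. This
gives $\Delta G(u)\ge-\frac43WG(u)$. Since $\rho=AG(u)^{3/2}$ and $m\ge0$,
\begin{equation}\label{eq:convex}
 \Delta w\ge\tfrac43G(u)\bigl(-W-3\pi A\,G(u)^{1/2}\bigr).
\end{equation}
Suppose that $M>3p+3\pi A\sqrt p$. By \eqref{eq:psi} and \eqref{eq:contact},
the bracket in \eqref{eq:convex} is positive on $\{w>M-p/4\}$. Kato's
inequality makes $(w-M+p/4)_+$ subharmonic on the torus, hence constant
almost everywhere.

At every point $w$ is the limit of its averages, so its essential supremum is
$M$. Thus $w=M$ almost everywhere, and \eqref{eq:convex} forces $\rho=0$.
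This contradicts $\int_{\TL}\rho=m(\TL)>0$. Consequently
$M\le3p+3\pi A\sqrt p$.

\smallskip\noindent\textit{Positive temperature.}\quad
Let $w(x)=M$. By \eqref{eq:lower}, for $0<\epsilon\le z_0$ there is a measure
$0\le\nu\le m$ of mass $\epsilon$ carried by $B(x,R_0)$. With the Green
operator of $B(x,2R_0)$, put
\[
 H=4\pi\Gr\nu,\qquad z=H-4\pi A\,\Gr(H^{3/2}).
\]
By \eqref{eq:psi}, $\Delta(z-\psi)\ge4\pi A(H^{3/2}-\psi^{3/2})$. The right
side is nonnegative where $z>\psi$. Thus $(z-\psi)_+$ is subharmonic. It is
bounded by $H$, which vanishes on the boundary, so $z\le\psi$.

We have $H(x)\ge\epsilon/(2R_0)$ and $\|H\|_{5/2}\le C_{R_0}\epsilon$. Hence
$\psi(x)\ge\epsilon/(2R_0)-C_{R_0}\epsilon^{3/2}$. A small $\epsilon$ gives
$\psi(x)\ge\psi_0$, where $\psi_0>0$ depends only on $R_0$ and $z_0$. At $x$
we have $\rho=A\psi^{3/2}$, so \eqref{eq:cutoff} and \eqref{eq:contact} give
\[
 A\psi_0^{3/2}\le\rho(x)\le C_2(2p)^{5/2}/M.
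\]
This bounds $M$.
\end{proof}

\section{The infinite-volume limit}\label{sec:limit}

We identify $L^2(\TL)$ with $L^2(\Lambda_L)$ and extend operators by zero to
$L^2(\R^3)$.

\begin{lemma}\label{lem:closed}
Let $m_n\to m$ vaguely. Let $(\gamma_n,\varphi_n)$ be solutions for $m_n$
satisfying \eqref{eq:main} with fixed constants. Suppose that they live on
tori whose sides tend to infinity, or that $T=0$ and they live on $\R^3$ with
each $m_n$ satisfying \eqref{eq:growth}. Then, along a subsequence,
$\varphi_n\to\varphi$ in $L^2_{\rm loc}$ and $\gamma_n\to\gamma$ weakly. If
$m$ satisfies \eqref{eq:growth}, then $(\gamma,\varphi)$ is a solution on
$\R^3$ satisfying \eqref{eq:main}.
\end{lemma}
\begin{proof}
Vague convergence gives $V_n\to V$ in $L^q_{\rm loc}$ for $q<3$. The
functions $\varphi_n$ are bounded in $L^{5/2}_{\rm loc}$, and their
Laplacians are locally bounded measures. They are therefore precompact in
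$L^2_{\rm loc}$. Density matrices are precompact in the weak operator
topology. This gives the subsequence.

We claim that $K_\chi[\gamma_n]$ is bounded for each $\chi$. If $T=0$, this
follows from \eqref{eq:ims}. If $T>0$, apply Lemma~\ref{lem:pauli} to $W_n+E$
with $r=(1+E_+)^{-1/2}$, $M=0$, and $Y=(W_n)_++E_+$. It bounds the density of
$\one(h_n\le E)$ locally by $C(1+E_+)^{3/2}$. Then \eqref{eq:ims} gives
$K_\chi[\one(h_n\le E)]\le C(1+E_+)^{5/2}$, and integration against $|f'(E)|$
proves the claim.

By Rellich's theorem, $\chi\gamma_n\chi\to\chi\gamma\chi$ in trace norm.
Hence $\rho_n\to\rho$ in $L^1_{\rm loc}$ and $W_n\to W$ in $L^2_{\rm loc}$.
Poisson's equation and \eqref{eq:main} pass to the limit.

Finally, $h_nu\to hu$ for $u\in C_c^\infty$, which is a core for $h$ by
Lemma~\ref{lem:sa}. Thus $g(h_n)\to g(h)$ strongly for every bounded
continuous $g$ \cite[Theorems VIII.20 and VIII.25]{RS}. For $T>0$ this proves
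\eqref{eq:fermi}. For $T=0$ it gives $g_1(h)\le\gamma\le g_2(h)$ whenever
$g_1\le\one_{(-\infty,0)}$ and $g_2\ge\one_{(-\infty,0]}$ are bounded and
continuous. Monotone limits give \eqref{eq:fermi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,(ii)]
The measures $m_L$ are nonzero for large $L$ and converge vaguely to $m$. If
$m$ satisfies \eqref{eq:lower} and $L\ge2R_0$, then $m_L$ satisfies it with
$3R_0$ in place of $R_0$. Enlarge $C_*$ accordingly, and apply
Lemma~\ref{lem:torus}, part~(i), and Lemma~\ref{lem:closed}.
\end{proof}

\section{Screening at positive temperature}\label{sec:screen}

In this section $T>0$ and $v=0$. Under \eqref{eq:lower} and \eqref{eq:upper},
Theorem~\ref{thm:main} provides a solution whose potential has
$L^2_{\rm unif}$ norm bounded in terms of $T,R_0,z_0,z_1$. It is therefore
enough to prove \eqref{eq:screen} for any two solutions with potentials in
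$L^2_{\rm unif}$, with constants depending on $T$ and on their norms. The case
$m_1=m_2$ then gives uniqueness.

The positivity of the density response is also the mechanism in \cite{Le}. We
use it for the exact difference of two solutions, together with the weights
of Combes and Thomas \cite{CT}.

\subsection{Coercivity of the response}

Potentials in $L^2_{\rm unif}$ are infinitesimally bounded relative to
$-\Delta$. Thus $h_i=-\Delta-\varphi_i$ has domain $H^2$, and $h_i\ge-E_0$
for some $E_0\ge0$. Let $\Gamma$ be the positively oriented boundary of
\[
 \{z:\operatorname{Re}z\ge-E_0-1,\ |\operatorname{Im}z|\le
 T+(\operatorname{Re}z)_+\}.
\]
In this region $f$ is holomorphic and decays exponentially. For
$z\in\Gamma$ the resolvents $R_i=(z-h_i)^{-1}$ satisfy
$\|(1-\Delta)R_i\|\le C$. Hence $\|\xi R_i\|_{\HS}\le C\|\xi\|_2$, and
\begin{equation}\label{eq:B}
 \mathcal B(\xi,\eta)=-\frac1{2\pi i}\int_\Gamma f(z)
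 \Tr(\xi R_1\eta R_2)\dd z
\end{equation}
is a bounded bilinear form on $L^2$.

\begin{lemma}\label{lem:response}
For real $\xi\in H^1$ one has
$\|\nabla\xi\|_2^2+4\pi\mathcal B(\xi,\xi)\ge c\|\xi\|_2^2$.
\end{lemma}
\begin{proof}
The operator $(h_1+E_0+1)^{-1/2}\xi(h_2+E_0+1)^{-1/2}$ is Hilbert--Schmidt.
Apply the spectral theorem to left multiplication by $h_1$ and right
multiplication by $h_2$. It gives a positive measure $\nu$ on
$[-E_0,\infty)^2$ such that
\[
 \Tr\bigl(\xi g_1(h_1)\xi g_2(h_2)\bigr)=\iint g_1(s)g_2(t)\dd\nu(s,t)
\]
whenever $|g_i(s)|\le C/(1+|s|)$. By Cauchy's formula and the bound
$-f'(s)\ge e^{-|s|/T}/(4T)$,
\begin{equation}\label{eq:Blow}
 \mathcal B(\xi,\xi)=\iint\frac{f(s)-f(t)}{t-s}\dd\nu
 \ge c\iint e^{-(s+t)/T}\dd\nu
 =c\iint\xi(x)\xi(y)k(x,y)\dd x\dd y.
\end{equation}
Here $k$ is the pointwise product of the kernels of $e^{-h_1/T}$ and
$e^{-h_2/T}$. In particular $\mathcal B(\xi,\xi)\ge0$.

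Fix $i$, and let $k_\lambda$ be the kernel of
$\exp((\Delta+\lambda\varphi_i)/T)$. It is bounded, because the square root
of this operator maps $L^2$ into $H^2\subset L^\infty$. The Feynman--Kac
formula and the Schwarz inequality give $k_0^2\le k_1k_{-1}$ and
$k_1^2\le k_0k_2$. Consequently $ck_0^4\le k\le Ck_0$, where $k_0$ is a
Gaussian in $x-y$. Since $k$ is symmetric, the last integral in
\eqref{eq:Blow} equals
\[
 \iint\xi(x)^2k-\frac12\iint|\xi(x)-\xi(y)|^2k
 \ge c\|\xi\|_2^2-C\|\nabla\xi\|_2^2.
\]
Use this bound for a small fraction of $\mathcal B(\xi,\xi)$ and positivity
for the rest.
\end{proof}

\subsection{Exponential weights}

\begin{proof}[Proof of Theorem~\ref{thm:screen}]
Put $\theta(y)=-\delta\sqrt{1+|y-x|^2}$ with $0<\delta\le1/2$. On $H^2$ we
have $e^\theta h_1=h_1^\theta e^\theta$, where
\[
 h_1^\theta=h_1+2\nabla\theta\cdot\nabla+\Delta\theta-|\nabla\theta|^2.
\]
For small $\delta$, a Neumann series defines $R_1^\theta=(z-h_1^\theta)^{-1}$
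and gives $\|(1-\Delta)(R_1^\theta-R_1)\|\le C\delta$ on $\Gamma$. Define
$\mathcal B_\theta$ by \eqref{eq:B} with $R_1^\theta$ in place of $R_1$. Then
$\|\mathcal B_\theta-\mathcal B\|\le C\delta$.

The function $\eta=e^\theta(\varphi_1-\varphi_2)$ lies in $L^2$. The
resolvent identity gives
\begin{equation}\label{eq:difference}
 e^\theta(\gamma_1-\gamma_2)=-\frac1{2\pi i}\int_\Gamma
 f(z)R_1^\theta\eta R_2\dd z,\qquad
 \int\xi e^\theta(\rho_1-\rho_2)=\mathcal B_\theta(\xi,\eta).
\end{equation}
The second formula follows from the first for $\xi\in C_c^\infty$. It extends
to $\xi\in L^2$, since $f(h_i)\le e^{-h_i/T}$ makes the densities bounded.

To remove the nuclear singularities, put
$Y=(m_1-m_2)*(e^{-|\cdot|}/|\cdot|)$ and $w=\varphi_1-\varphi_2-Y$.
Minkowski's inequality gives
\[
 \|e^\theta Y\|_2\le CJ,\qquad J=\int e^\theta\dd|m_1-m_2|.
\]
Moreover $-\Delta w=Y-4\pi(\rho_1-\rho_2)$, so $\xi=e^\theta w\in H^2$. Test
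this equation with $e^{2\theta}w$. Since $\eta=\xi+e^\theta Y$,
\[
 \|\nabla\xi\|_2^2-\int|\nabla\theta|^2\xi^2+4\pi\mathcal B_\theta(\xi,\xi)
 =\int\xi e^\theta Y-4\pi\mathcal B_\theta(\xi,e^\theta Y).
\]
Lemma~\ref{lem:response} gives $(c-C\delta)\|\xi\|_2^2\le CJ\|\xi\|_2$. For
small $\delta$ it follows that $\|\eta\|_2\le CJ$. By \eqref{eq:difference},
the same bound holds for $\|e^\theta(\rho_1-\rho_2)\|_2$ and
$\|e^\theta(\gamma_1-\gamma_2)\|_{\HS}$. This proves \eqref{eq:screen}.
\end{proof}

\section{Random nuclei at zero temperature}\label{sec:random}

Here $T=0$ and $v=0$. Throughout this section a solution means a solution
satisfying \eqref{eq:main}, either on a torus or on $\R^3$ under
\eqref{eq:growth}. We write $\phi=\varphi-V$ and $F=-\nabla\phi$, and define
$\mathfrak e$ by \eqref{eq:energy}. On each cube $Q_j=j+Q$, $j\in\Z^3$,
\begin{equation}\label{eq:cell}
 \int_{Q_j}(\rho+V\rho+\phi^2+\tau+|F|^2)\le C\bigl(1+m(B(j,5))\bigr)^3.
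\end{equation}
The first three terms are bounded by \eqref{eq:V} and \eqref{eq:main}, and
the fourth by \eqref{eq:K} and \eqref{eq:ims}. For the last one, write $\phi$
in $B(j,2)$ as
\[
 (\one_{B(j,5)}m)*\min\{|\cdot|^{-1},\tfrac13\}
 -(\one_{B(j,2)}\rho)*|\cdot|^{-1}+\text{a harmonic function}.
\]
The first kernel is Lipschitz. The second term has gradient bounded in $L^2$
by $C\|\rho\|_{L^{6/5}(B(j,2))}$. Interior estimates apply to the third.

\subsection{Local minimality}

The bound on $\phi$ allows us to localize the convexity of the energy.

\begin{lemma}\label{lem:minimal}
Let $(\gamma,\varphi)$ be a solution and $\chi\in C_c^\infty$ real. Let
$\gamma'$ be a density matrix and $F'$ a vector field. Suppose that, near the
support of $\chi$, the function $\tau'+|F'|^2$ is integrable and
$\dv F'=4\pi(\widetilde m-\rho')$. Then
\begin{equation}\label{eq:minimal}
 \int\chi^2(\mathfrak e'-\mathfrak e)\ge\mathcal R_\chi
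 +\frac1{16\pi}\int\chi^2|F'-F|^2
 -\int\bigl(|\nabla\chi|^2+|\chi\Delta\chi|\bigr)(\rho+\rho'+\phi^2),
\end{equation}
where
\[
 \mathcal R_\chi=\|h_+^{1/2}\chi\gamma'^{1/2}\|_{\HS}^2
 +\|h_-^{1/2}\chi(1-\gamma')^{1/2}\|_{\HS}^2.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:ims}, $h_-^{1/2}$ times any cutoff is Hilbert--Schmidt. The
identity
\[
 \int(|\nabla u|^2-\varphi|u|^2)=\|h_+^{1/2}u\|_2^2-\|h_-^{1/2}u\|_2^2
\]
therefore extends from $C_c^\infty$ to compactly supported $u\in H^1$. Sum it
over $u=\chi\gamma'^{1/2}e_j$ to obtain
\[
 K_\chi[\gamma']-\int\chi^2\varphi\rho'=\mathcal R_\chi-\Tr(\chi h_-\chi).
\]
Together with \eqref{eq:ims} and \eqref{eq:K}, this gives
\[
 \int\chi^2\bigl(\tau'-\tau-V(\rho'-\rho)\bigr)
 =\mathcal R_\chi+\int\chi^2\phi(\rho'-\rho)
 -\int|\nabla\chi|^2\rho+\int\chi\Delta\chi\,(\rho'-\rho).
\]
Put $D=F'-F$, so that $\dv D=-4\pi(\rho'-\rho)$. Integration by parts yields
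\begin{align*}
 \int\chi^2\phi(\rho'-\rho)+\frac1{8\pi}\int\chi^2(|F'|^2-|F|^2)
 &=\frac1{8\pi}\int\chi^2|D|^2+\frac1{2\pi}\int\chi\phi\nabla\chi\cdot D\\
 &\ge\frac1{16\pi}\int\chi^2|D|^2-\frac1\pi\int|\nabla\chi|^2\phi^2.
\end{align*}
The last two displays prove \eqref{eq:minimal}.
\end{proof}

If $\chi$ is supported inside $\Lambda_L$, a solution on $\TL$ and a solution
on $\R^3$ can each serve as the competitor for the other. One extends or
compresses the density matrix.

\begin{corollary}\label{cor:local}
Suppose that the nuclei of two solutions agree on $B(0,2R+3)$. In the case of
a torus, suppose also that this ball lies in $\Lambda_L$. Then
\[
 \int_{B(0,R)}|\nabla(\varphi_1-\varphi_2)|^2
 \le\frac C{R^2}\int_{B(0,2R)}(1+V)^2.
\]
\end{corollary}
\begin{proof}
Take $\chi=1$ on $B(0,R)$, supported in $B(0,2R)$, with
$|\nabla\chi|^2+|\chi\Delta\chi|\le CR^{-2}$. Add the two instances of
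\eqref{eq:minimal} and use \eqref{eq:main}.
\end{proof}

\subsection{The stationary potential}

We first construct a translation-invariant joint law of the nuclei and a
solution, in the spirit of the metastates of Aizenman and Wehr \cite{AW}.

\begin{proof}[Proof of Theorem~\ref{thm:random}\,(i)]
The moment assumption gives $\sum_j\mathbb P(m(Q_j)>|j|)<\infty$. Hence
\eqref{eq:growth} holds almost surely. By ergodicity $m\ne0$ almost surely.
Fix one such realization for which the empirical distribution of the
translates by $j\in\Lambda_n\cap\Z^3$ converges to the law of $m$. Choose a
solution for it by Theorem~\ref{thm:main}.

Give triples $(m,\gamma,\varphi)$ the product of the vague, weak operator,
and $L^2_{\rm loc}$ topologies. This is a Polish space. Let $\mathcal K$ be
the closure of the $\Z^3$-orbit of the chosen triple. By
Lemma~\ref{lem:closed}, the projection of $\mathcal K$ to the first factor is
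proper, and every point of $\mathcal K$ satisfying \eqref{eq:growth} is a
solution. The empirical distributions of the translated triples are therefore
tight. A limit point is a translation-invariant law $\mathbb Q$, carried by
solutions, whose first marginal is the law of $m$. Its conditional laws
$\mathbb Q_m$ are almost surely covariant under translations.

Given $m$, draw two solutions independently from $\mathbb Q_m$. Their joint
law is translation invariant. Taking expectations in
Corollary~\ref{cor:local} gives
\[
 R^3\,\EE\int_Q|\nabla(\varphi_1-\varphi_2)|^2\le CR
\]
for large $R$. The expectation must vanish. Thus, for almost every $m$, the
law $\mathbb Q_m$ is carried by solutions $(\gamma,\varphi_0+c)$ with a fixed
$\varphi_0$ and a bounded real number $c$. They all have the same density.

We claim that the mean of $(\gamma,\varphi)$ under $\mathbb Q_m$ is again a
solution. If $c$ is almost surely constant, this follows because
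\eqref{eq:fermi} is a convex condition on $\gamma$. Otherwise, consider two
of these solutions with $c_1<c_2$. With $h_0=-\Delta-\varphi_0$,
\[
 \gamma_1\le\one(h_0\le c_1)\le\one(h_0<c_2)\le\gamma_2.
\]
Equality of the densities forces $\gamma_1=\gamma_2$. Hence $\gamma$ is
almost surely constant, and \eqref{eq:fermi} holds for every $c$ between two
attained values. In particular it holds for the mean of $c$. This proves the
claim. The mean satisfies \eqref{eq:main} and is a measurable covariant
function of $m$, so it is stationary.
\end{proof}

\subsection{Minimizers and supercells}

\begin{proof}[Proof of Theorem~\ref{thm:random}\,(ii)]
By \eqref{eq:cell}, the pair $(\gamma,F)$ from part~(i) is admissible. Let
$(\gamma',F')$ be any admissible pair. The Lieb--Thirring inequality and
\eqref{eq:V} give $\EE\int_QV\rho'<\infty$. For $R\in4\mathbb N$ choose
$\chi_R=1$ on $\Lambda_R$, supported in $\Lambda_{R+2}$ and bounded in $C^2$
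uniformly in $R$. The expectation of \eqref{eq:minimal} gives
\[
 \mathcal E[\gamma',F']-\mathcal E[\gamma,F]\ge
 R^{-3}\EE\mathcal R_{\chi_R}+\frac1{16\pi}\EE\int_Q|F'-F|^2-O(R^{-1}).
\]
Hence $(\gamma,F)$ is a minimizer. If $F'=F$ and \eqref{eq:scf} holds, then
$\rho'=\rho$ and $(\gamma',\varphi)$ is also a stationary solution. The same
argument shows that $(\gamma',F')$ is a minimizer.

Conversely, let $(\gamma',F')$ be a minimizer. Then $F'=F$ and
$\EE\mathcal R_{\chi_R}=O(R^2)$. With $g=\min\{h_+,1\}^{1/2}$,
\[
 \mathcal R_{\chi_R}\ge\sum_{j\in\Lambda_{R/2}\cap\Z^3}
 \|\gamma'^{1/2}\chi_R\,g\one_{Q_j}\|_{\HS}^2.
\]
By stationarity there are $j_R\in\Lambda_{R/2}$ such that
\[
 \EE\|\gamma'^{1/2}\chi_R(\cdot+j_R)\,g\one_Q\|_{\HS}^2=O(R^{-1}).
\]
The translated cutoffs converge strongly to the identity. Fatou's lemma gives
$\gamma'^{1/2}g\one_Q=0$ almost surely, and stationarity gives
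$\gamma'^{1/2}g=0$. Thus $\gamma'\le\one(h\le0)$. The second term of
$\mathcal R_{\chi_R}$ gives $1-\gamma'\le\one(h\ge0)$ in the same way. This
is \eqref{eq:scf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:random}\,(iii)]
Let $L>30$ and take a supercell solution attaining $E_L$. Choose $\chi=1$ on
$\Lambda_{L-10}$, supported in $\Lambda_{L-8}$ and bounded in $C^2$ uniformly
in $L$. Near its support, $m$ and $m_L$ have the same $V$ and the same
$\widetilde m$. Apply \eqref{eq:minimal} in both directions, and use
\eqref{eq:cell} in the boundary layer. This gives
\[
 \Bigl|E_L-\int_{\Lambda_L}\mathfrak e\Bigr|
 \le C\sum_{Q_j\subset\Lambda_{L+30}\setminus\Lambda_{L-30}}(1+m(Q_j))^3.
\]
The estimate also holds if $m_L=0$, with the zero density matrix and zero
potential as the supercell solution.

The right side has expectation $O(L^2)$. It is the difference of two ergodic
sums over cubes, and so is almost surely $o(L^3)$. The integral
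$\int_{\Lambda_L}\mathfrak e$ has expectation $L^3I$, and the ergodic theorem
gives $L^{-3}\int_{\Lambda_L}\mathfrak e\to I$ almost surely. This proves the
statements about $E_L$. The last statement follows from
Corollary~\ref{cor:local} with $R=L/5$ and the ergodic theorem for
$(1+V)^2$.
\end{proof}

\appendix
\section{The Green function inequality}\label{app:green}

We prove \eqref{eq:green}. For $y,z$ in the unit ball put
\[
 d_z=1-|z|^2,\qquad \ell=|z-y|,\qquad \ell_*=(\ell^2+d_zd_y)^{1/2}.
\]
Then $\ell_*\ge\ell$ and $\ell_*\ge1-|z||y|\ge d_z/2$. The Green function $g$
satisfies
\[
 4\pi g(z,y)=\frac1\ell-\frac1{\ell_*}\le\frac{d_zd_y}{\ell\,\ell_*^2}.
\]
Hence $d_zg(z,y)\le Cd_y/\ell$ and $g(z,y)\le Cd_y/\ell^2$. Since $g(0,z)$ is
comparable to $d_z/|z|$,
\[
 \int g(0,z)g(z,y)^{3/2}\dd z
 \le Cd_y^{3/2}\int_{|z|<1}\frac{\dd z}{|z||z-y|^2}
 \le Cd_y^{3/2}\log\frac2{|y|}\le Cg(0,y)^{3/2}.
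\]
Minkowski's inequality in $L^{3/2}(g(0,z)\dd z)$ now gives \eqref{eq:green}
for Green potentials of nonnegative measures. Every nonnegative superharmonic
function in the ball is an increasing limit of such potentials. Monotone
convergence completes the proof.

\section{Self-adjointness}\label{app:sa}

We prove Lemma~\ref{lem:sa}. Suppose that $u$ and $(-\Delta-W)u$ belong to
$L^2$. Since $W\in L^{5/2}_{\rm loc}$, elliptic regularity gives successively
$u\in L^{30/7}_{\rm loc}$, $u\in L^\infty_{\rm loc}$, and
$u\in H^2_{\rm loc}$.

For $\lambda\ge1$ and $\xi\in H^1$, Hardy's inequality implies
\[
 \int_{B(y,3)}\frac{|\xi(x)|^2}{|x-y|}\dd x
 \le\int_{B(y,4)}\bigl(\lambda^{-1}|\nabla\xi|^2+C\lambda|\xi|^2\bigr).
\]
Let $\xi$ be supported in $B(0,2R)$, with $R\ge1$. Integrate this inequality
against $\dd m(y)$, use \eqref{eq:growth}, and take $\lambda$ to be a large
multiple of $R$. We obtain
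\[
 \int|W||\xi|^2\le\tfrac12\|\nabla\xi\|_2^2+CR^2\|\xi\|_2^2.
\]

Now suppose that $(-\Delta-W)u=\pm iu$ with $u\in L^2$. Choose $0\le\chi\le1$
equal to one on $B(0,R)$, supported in $B(0,2R)$, with $|\nabla\chi|\le C/R$.
Test the equation with $\chi^2\overline u$. The real part gives
$\|\nabla(\chi u)\|_2\le CR\|u\|_2$. The imaginary part then gives
\[
 \|\chi u\|_2^2\le2\|u\nabla\chi\|_2\|\nabla(\chi u)\|_2
 \le C\|u\|_2\|u\|_{L^2(|x|>R)}.
\]
Letting $R\to\infty$ shows that $u=0$. Both deficiency indices therefore
vanish.

\end{document}
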